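\documentclass[12pt,leqno]{article}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\CO}{{\mathcal O}}
\newcommand{\CB}{{\mathcal B}}
\newcommand{\CD}{{\mathcal D}}
\newcommand{\CP}{{\mathcal P}}
\newcommand{\CX}{{\mathcal X}}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Aff}{\mathbb A}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Nrd}{\mathrm{Nrd}}
\newcommand{\Ker}{\mathrm{Ker}}
\newcommand{\Coker}{\mathrm{Coker}}
\newcommand{\Cor}{\mathrm{Cor}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\dv}{\mathrm{div}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\inv}{\mathrm{inv}}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\et}{\mathrm{et}}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\Spec}{Spec}
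\font\cyr=wncyr10 \newcommand{\Sha}{\hbox{\cyr X}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title{On the Hasse principle for the third unramified cohomology of surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a smooth projective surface over a number field $K$. We prove that an unramified class in $H^3(K(X),\QQ/\ZZ(2))$ which vanishes over every completion of $K$ is zero, provided that it is split by a Severi--Brauer variety of squarefree index over $K$. This extends the Hasse--Schilling theorem on reduced norms to function fields of surfaces. If $X$ has a zero-cycle of degree one, we prove the same for sums of cup products of constants with Brauer classes split by a cyclic extension of prime degree. Nothing is assumed about the geometry of $X$ or about Tate--Shafarevich groups. Consequently, the local--global conjecture of Colliot-Th\'el\`ene and Sansuc holds for rational surfaces with a zero-cycle of degree one and a splitting group of squarefree order.
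\end{abstract}
\tableofcontents

\section{Introduction}

Let $K$ be a number field and $X$ a smooth projective geometrically connected variety of dimension $d\geq 1$ over $K$. The map
$$
H^{i}(K(X),\QQ/\ZZ(i-1))\lra \prod_v H^{i}(K_v(X),\QQ/\ZZ(i-1))
$$
is injective for $i=d+2$, by Kato \cite{Kat} for curves and by Jannsen \cite{Jan} in general. One degree lower, its kernel is a much harder invariant. For a curve with a proper regular model $\CX$, the unramified classes in this kernel form $\Br(\CX)$, apart from conditions at the real places. Artin and Grothendieck \cite{Gro} identified that group with $\Sha(\Pic^0_{X/K})$ up to finite groups, and Artin asked whether it is finite. Qin \cite{Qin} extended their comparison to every $d$, keeping the degree $i=2$. His guide was Colliot-Th\'el\`ene's conjectural description \cite{CT95} of zero-cycles by means of Manin's pairing. The local--global part of that description leads instead to the degree $i=d+1$. This article treats that degree for surfaces.

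From now on $X$ is a surface. We write $H^3(F)$ for $H^3(F,\QQ/\ZZ(2))$, and $H^3_{\nr}(X)\subset H^3(K(X))$ for the classes with trivial residue along every curve on $X$. Put
$$
\Sha^3(X):=\Ker\Big(H^3_{\nr}(X)\lra\prod_v H^3(K_v(X))\Big).
$$

\subsection*{The Hasse principle in degree three}
There is an exact sequence (cf. \cite{Kah96})
$$
0\lra \CH_0(X)\lra H^4_{\et}(X,\ZZ(2))\lra H^3_{\nr}(X)\lra 0 .
$$
Suppose that a class in the middle group is represented by a zero-cycle over every $K_v$. Then the obstruction to representing it over $K$ lies in $\Sha^3(X)$. The following is the number field version of a question of Colliot-Th\'el\`ene and Kahn \cite{CTK} on threefolds over finite fields.

\begin{ques}\label{question}
Is $\Sha^3(X)=0$?
\end{ques}

\subsection*{The conjecture of Colliot-Th\'el\`ene and Sansuc}
For $X$ geometrically rational, Colliot-Th\'el\`ene and Sansuc \cite{CTS} conjectured that the complex
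\begin{equation}\label{cts}
A_0(X)\lra\bigoplus_v A_0(X_{K_v})\lra \Hom\big(H^1(K,\Pic(X_{\bar K})),\QQ/\ZZ\big)
\end{equation}
is exact, where $A_0$ denotes the Chow group of zero-cycles of degree $0$. Salberger \cite{Sal} proved this for conic bundles. His method was developed into a general fibration theorem by Harpaz and Wittenberg \cite{HW}. It does not apply to del Pezzo surfaces of degree $1$ or $2$ and Picard rank one. Results on other surfaces, such as \cite{CT00,CTSS}, also use a special fibration, and they assume that certain Tate--Shafarevich groups are finite. For rationally connected varieties over global function fields, see the recent work of Tian and Xu \cite{TX}.

\subsection{Main results}
We do not settle Question \ref{question} in full, and we prove nothing new about Artin's question. We show that, for an arbitrary surface, $\Sha^3(X)$ contains no nonzero class of two natural types.

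\begin{thm}\label{mainA}
Let $A$ be a central simple $K$-algebra and let $f\in K(X)^*$. Assume that
\begin{itemize}
\item[(i)] for every integral curve $D\subset X$, the index of $A_{K(D)}$ divides $\ord_D(f)$;
\item[(ii)] for every place $v$ at which $A$ is ramified, $f$ is a reduced norm from $A_{K_v(X)}$.
\end{itemize}
Then $[A]\cup(f)=0$ in $H^3(K(X))$.
\end{thm}

\begin{cor}\label{HS}
Assume that the index of $A$ is squarefree.
\begin{itemize}
\item[(a)] An element of $K(X)^*$ is a reduced norm from $A$ if and only if it is one over every $K_v(X)$ and over the completion of $K(X)$ along every curve on $X$.
\item[(b)] If $P$ is the Severi--Brauer variety of $A$, then $\Sha^3(X)\to H^3(K(X\times P))$ is injective.
\end{itemize}
\end{cor}

In dimension $0$, statement (a) is the theorem of Hasse, Schilling and Maass. In dimension $1$ it follows from Kato's theorem, since $H^3$ is then the top degree. For surfaces $H^3$ lies below the top degree, and Jannsen's theorem does not cover it.

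\begin{thm}\label{mainB}
Assume that $X$ has a zero-cycle of degree one. Let $L/K$ be cyclic of prime degree, let $\chi_1,\dots,\chi_r\in\Ker(\Br(X)\to\Br(X_L))$, and let $b_1,\dots,b_r\in K^*$. If $\sum_i\chi_i\cup(b_i)$ vanishes in $H^3(K_v(X))$ for every $v$, then it vanishes in $H^3(K(X))$.
\end{thm}

\begin{thm}\label{rational}
Let $X$ be a geometrically rational surface with a zero-cycle of degree one, and let $G$ be the image of $G_K$ in $\mathrm{Aut}(\Pic(X_{\bar K}))$. If $\ell$ is a prime with $\ell^2\nmid |G|$, then the $\ell$-primary part of \eqref{cts} is exact. In particular, \eqref{cts} is exact when $|G|$ is squarefree.
\end{thm}

In \S\ref{applications} we also deduce a finiteness statement, and we show that a nonreal function field of a surface over a number field has level at most $4$. Jannsen and Sujatha \cite{JS} proved the latter for a large class of surfaces.

\subsection{Sketch of proofs}
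Let $M$ be the variety of pairs consisting of an equation $s$ of a smooth curve in a fixed linear system on $X$ and a point of the Picard scheme of that curve. The obstruction to representing the point by a line bundle is a class $\alpha\in\Br(M)$, and $\alpha$ dies on the universal curve. Weil reciprocity then shows that $m\mapsto \Cor(\alpha(m)\cup(s_m))$ kills the principal divisors, with a condition at the boundary, on curves in $M$. This map also kills every closed point with $\alpha(m)=0$. By class field theory, that is a local condition on $m$.

As a result, the invariant of a zero-cycle on $M$ vanishes once its local components with $\alpha\neq0$ occur in nearby pairs of opposite sign (Proposition \ref{rigidity}). The proof moves a divisor inside its own linear equivalence class. It never needs a new divisor class, which is why Tate--Shafarevich groups do not appear.

It remains to produce such zero-cycles. A function as in Theorem \ref{mainA} is the equation of a sheaf of $A$-modules supported on a curve. Over $K_v$, a computation in a Grothendieck group shows that this sheaf and an explicit sheaf with trivial invariant have, after stabilization, a common degeneration (Proposition \ref{degeneration}). A generic resolution turns the two sheaves into nearby points of $M(K_v)$.

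The explicit sheaf involves local points of $X$, which can in general be approximated only over an extension $K'$ of uncontrolled degree. We therefore replace $A$ by an algebra over $K'$ which is ramified at just one place above $v$. The other places above $v$ then play no role.

\subsection{Notation and Terminology}
\subsubsection*{Fields and cohomology}
All fields have characteristic $0$. We denote by $\bar k$ an algebraic closure of $k$ and by $G_k$ its Galois group. A \emph{place} may be finite or archimedean. We identify $\Br(F)$ with $H^2(F,\QQ/\ZZ(1))$, and $\Cor$ denotes corestriction.

\subsubsection*{Sections}
We fix a very ample line bundle $H$ on $X$ and a nonzero section $h$ of $H$. For a nonzero rational section $s$ of $H^j$, we write $\tilde s$ for the function $s/h^j$.

\subsubsection*{Modules}
Let $k\supset K$ be a field and $A$ a central simple $k$-algebra of degree $n$. A \emph{module} is a coherent sheaf of right $A\otimes\CO_{X_k}$-modules. It is \emph{torsion} if its support has dimension at most $1$. For a torsion module $Q$, put
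$$
c(Q)=\sum_{D}\tfrac1n\,\mathrm{length}_{\CO_{X_k,D}}(Q_D)\cdot D,
$$
where $D$ runs over the integral curves on $X_k$. A \emph{pair of degree $e$} is a couple $(Q,s)$, where $Q$ is a torsion module and $s\in H^0(X_k,H^{ne})$ is a nonzero section with $\dv(s)=c(Q)$.

Put $A(m)=A\otimes H^m$. A \emph{square map} is an injective morphism
$$
a:\bigoplus_{i=1}^rA(m_i')\lra\bigoplus_{i=1}^rA(m_i),
$$
and its \emph{shape} is the list of the $m_i$ and $m_i'$. Its reduced norm $\Nrd(a)$ is a section of $H^{n\sum(m_i-m_i')}$.

If an \'etale $k$-algebra $E$ splits $A$, then $V_E$ denotes the $A\otimes_kE$-module which is free of rank $n$ over $E$. It is unique up to isomorphism. For $x\in X(E)$, the direct image $x_*V_E$ on $X_k$ is a module of finite length.

\subsubsection*{Curves}
For a smooth geometrically connected affine curve $B$, let $\bar B$ be its smooth compactification and $\infty=\bar B- B$, with the reduced structure. Denote by $\Pic(\bar B,\infty)$ the group of divisors on $B$ modulo divisors of functions which are equal to $1$ on $\infty$. Its degree $0$ part is the group of rational points of the generalized Jacobian of $(\bar B,\infty)$.

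\section{Preliminary}

\subsection*{Galois cohomology}
We use the following known results.

\begin{prop}\label{known}
Let $A$ be a central simple algebra over a field $F$, and let $f\in F^*$.
\begin{itemize}
\item[(a)] If $f$ is the reduced norm of a matrix over $A$, then $[A]\cup(f)=0$.
\item[(b)] If the index of $A$ is squarefree and $[A]\cup(f)=0$, then $f$ is a reduced norm from $A$.
\item[(c)] If the index of $A$ is squarefree and $P$ is its Severi--Brauer variety, then the kernel of $H^3(F)\to H^3(F(P))$ is $[A]\cup F^*$.
\item[(d)] If $E/F$ is cyclic of prime degree with character $\psi$, then
$$K_2(E)\stackrel{N}{\lra}K_2(F)\stackrel{\psi\cup}{\lra}H^3(F)$$
is exact.
\end{itemize}
\end{prop}

Here (a) follows from the projection formula. Statements (b) and (d) are due to Merkurjev and Suslin \cite[Thm. 12.2 and \S15]{MS}. For (c), the quotient of the kernel by $[A]\cup F^*$ is the torsion subgroup of $\CH^2(P)$ by \cite{Pey}, and this subgroup vanishes for squarefree index by \cite[\S8]{MS}.

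\subsection*{Torsion modules}
\begin{lem}\label{cycle}
Let $A$ be a central simple $k$-algebra of degree $n$.
\begin{itemize}
\item[(a)] The map $c$ is additive and commutes with extension of $k$. Its kernel on the Grothendieck group of torsion modules is generated by the modules of finite length.
\item[(b)] An effective divisor $\sum m_DD$ has the form $c(Q)$ if the index of $A_{K'}$ divides $m_D$ for every $D$, where $K'=k(D)$.
\item[(c)] For a square map $a$, one has $c(\Coker\, a)=\dv(\Nrd(a))$.
\end{itemize}
\end{lem}
\begin{proof}
Additivity and compatibility with extension of $k$ are clear. The quotient of the category of torsion modules by the modules of finite length is the direct sum, over $D$, of the categories of $A\otimes\CO_{X_k,D}$-modules of finite length. Each of these has a single simple object, whose dimension over $k(D)$ is $n$ times the index of $A_{k(D)}$. This gives (b), and (a) follows from the localization sequence for $K_0$. For (c), split $A$. The claim becomes the formula for the length of the cokernel of a square matrix over a discrete valuation ring.
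\end{proof}

\subsection*{The Picard scheme and reciprocity}
Fix integers $j>0$ and $d$. Let $U$ be the open subset of the affine space $H^0(X,H^j)$ formed by the sections whose zero scheme is a smooth curve. These curves are geometrically connected, since they are ample. Let $\CD\to U$ be the universal curve, and put
$$
M=M_{j,d}=\Pic^d_{\CD/U}.
$$
This is a smooth quasi-projective geometrically connected $K$-variety. The Leray spectral sequence gives an exact sequence
$$
\Pic_{\CD/U}(M)\lra \Br(M)\lra\Br(\CD\times_UM).
$$
Let $\alpha\in\Br(M)$ be the image of the tautological element. Thus $\alpha$ vanishes on $\CD\times_UM$.

Let $Z$ be a $k$-scheme with a morphism to $U$, and let $C$ be an $A$-module on $\CD\times_UZ$ which is locally free of rank $n$ over the structure sheaf. After splitting $A$, the module $C$ corresponds to a line bundle whose class is Galois invariant. If that line bundle has degree $d$, we obtain a morphism $Z\to M$. The pullback of $\alpha$ along it is $[A]$, up to a universal sign, and we choose the sign of $\alpha$ so that it is $[A]$.

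For a finite extension $K'/K$ and a point $m\in M(K')$ above $s_m\in U(K')$, define
$$
\Xi(m):=\Cor_{K'(X)/K(X)}\big(\alpha(m)\cup(\tilde s_m)\big)\in H^3(K(X)).
$$

\begin{lem}\label{reciprocity}
Let $B\to M$ be a morphism from a smooth geometrically connected affine curve over $K$. Let $g\in K(B)^*$ be equal to $1$ on $\infty$. Then
$$\sum_{b\in B}\ord_b(g)\,\Xi(b)=0.$$
\end{lem}
\begin{proof}
Put $F=K(X)$, and choose $\nu\geq1$ with $\nu\alpha=0$. The functions $\tilde s_b$ define an element $\varphi\in K(X\times B)^*=F(B)^*$. We apply Weil reciprocity (cf. \cite[Prop. 2.2]{Ros}) on $\bar B_F$ to
$$\alpha\cup(\varphi)\cup(g)\in H^4(F(B),\mu_\nu^{\otimes3}).$$

At a point above $\infty$, the function $g$ is a $\nu$-th power in the completion, so the residue is zero. Above a closed point $b\in B$ there is a single point. Since $\varphi$ is a unit there, the corestriction of the residue is $\ord_b(g)\Xi(b)$, up to a universal sign.

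Every other closed point lies above the generic point of $B$. At such a point $\alpha\cup(g)$ is unramified, so the residue can be nonzero only if $\varphi$ is not a unit. The only possible such point is the generic point of $\CD\times_UB$, and $\alpha$ vanishes there.
\end{proof}

\section{Local results}

\subsection{A common degeneration}
\begin{prop}\label{degeneration}
Let $A$ be a central simple $k$-algebra of degree $n$. Let $(Q,s)$ and $(Q',s')$ be pairs of the same degree such that $s/s'$ is a reduced norm from $A_{k(X)}$. Then there are square maps $a$ and $b$, an \'etale $k$-algebra $E$ splitting $A$, and a point $x\in X(E)$, with the following properties:
\begin{itemize}
\item[(a)] $s\cdot\Nrd(a)=s'\cdot\Nrd(b)$;
\item[(b)] the modules $Q\oplus\Coker\,a$ and $Q'\oplus\Coker\,b\oplus x_*V_E$ admit finite filtrations for which the direct sums of the graded pieces are isomorphic.
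\end{itemize}
Given finitely many such data with the same $n$, possibly over different fields, the shapes of $a$ and $b$ can be chosen to be the same for all of them.
\end{prop}
\begin{proof}
Write $s/s'=\Nrd(g)$. For large $m$, there is a nonzero section $t$ of $H^m$ such that $tg$ is a regular section of $A(m)$. Let $a,b:A(-m)\to A(0)$ be left multiplication by $t$ and by $tg$. Then (a) holds. By Lemma \ref{cycle}, there are modules $N^+$ and $N^-$ of finite length such that
$$
[Q]+[\Coker\,a]=[Q']+[\Coker\,b]+[N^+]-[N^-]
$$
in the Grothendieck group of torsion modules.

We first remove $N^-$. For large $m'$ and $r$, there are sections $t_1,t_2$ of $H^{m'}$ without common component and a surjection
$$\big(A\otimes\CO_{X_k}/(t_1,t_2)\big)^r\lra N^-.$$
Let $N'$ be its kernel. Let $a':A(-m')^r\to A(0)^r$ and $b':A(-2m')^r\to A(-m')^r$ be multiplication by $t_1$. The Koszul complex gives
$$[N']+[N^-]=[\Coker\,a']-[\Coker\,b'].$$
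Replace $a$ by $a\oplus a'$ and $b$ by $b\oplus b'$. This preserves (a). Let $N$ be the semisimplification of $N^+\oplus N'$. Then
$$Y=Q\oplus\Coker\,a\quad\text{and}\quad Y'=Q'\oplus\Coker\,b\oplus N$$
have the same class.

A simple module supported at a closed point $y$ has dimension $ni$ over $k(y)$, where $i$ is the index of $A_{k(y)}$. Its endomorphism algebra contains a field of degree $i$ over $k(y)$, and over that field the module has dimension $n$. Hence $N$ has the form $x_*V_E$.

The next step is Heller's argument \cite{Hel}. The equality $[Y]=[Y']$ is a consequence of finitely many short exact sequences. Collecting them according to their sign, we get exact sequences
$$0\to W_1\to W\to W_2\to0,\qquad 0\to W_1'\to W'\to W_2'\to0$$
of torsion modules and an isomorphism
$$
Y\oplus W_1\oplus W_2\oplus W'\cong Y'\oplus W\oplus W_1'\oplus W_2' .
$$
Thus $Y\oplus W\oplus W'$ and $Y'\oplus W\oplus W'$ have filtrations as in (b).

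Finally, choose a surjection $A(-m'')^{r'}\to W\oplus W'$ and a nonzero section $t_3$ of some $H^{m'''}$ which kills $W\oplus W'$. Let
$$a'':A(-m''-m''')^{r'}\lra A(-m'')^{r'}$$
be multiplication by $t_3$. Then $W\oplus W'$ is a quotient of $\Coker\,a''$. Adding $a''$ to both $a$ and $b$ therefore gives (b), and (a) still holds.

Each of $m,m',r,m'',r',m'''$ only had to be large enough, given the previous choices. This proves the last assertion.
\end{proof}

\subsection{From torsion modules to smooth curves}
A \emph{type} is a triple $T_i=A(-m_i)^{r_i}$, $i=0,1,2$, with $r_2=r_1-r_0>0$. A \emph{linking complex} of this type for a torsion module $Q$ is a complex
$$
T_2\stackrel{d_2}{\lra}T_1\stackrel{d_1}{\lra}T_0\stackrel{d_0}{\lra}Q\lra0
$$
which satisfies the following conditions, where $I=\Ker\,d_0$ and $\Omega=\Ker\,d_1$:
\begin{itemize}
\item it is exact at $Q$ and $T_0$, and $d_2$ is injective;
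\item $Q(m_0)$, $I(m_1)$ and $\Omega(m_2)$ have no higher cohomology;
\item $c(\Omega/T_2)$ is a nonempty smooth curve.
\end{itemize}

A \emph{family of pairs} over a smooth $k$-variety $Z$ consists of a $Z$-flat coherent $A\otimes\CO_{X\times Z}$-module and a section of $H^{ne}$ on $X\times Z$, which restrict to a pair $(Q_z,s_z)$ on every fibre. We require the Hilbert polynomial of $Q_z$ to be constant.

\begin{prop}\label{linking}
\begin{itemize}
\item[(a)] Finitely many torsion modules, over algebras of the same degree $n$, admit linking complexes with the same integers $m_i$ and $r_i$.
\item[(b)] For a family of pairs over $Z$, the linking complexes of a given type are represented by a scheme $\CP\to Z$. It is obtained from $Z$ by passing finitely many times to an open subscheme or to the total space of a vector bundle.
\item[(c)] There is a morphism $\lambda:\CP\to M_{j,d}$, where $j$ and $d$ depend only on $n$, the integers $m_i$ and $r_i$, the degree $e$, and the Hilbert polynomial. Its value at a point $y$ above $z$ depends only on the pair $(Q_z,s_z)$ with its linking complex. If $y$ has values in a field $k'$, then $\alpha(\lambda(y))=[A_{k'}]$, and $\tilde s_{\lambda(y)}/\tilde s_z$ is the reduced norm of a matrix over $A_{k'(X)}$.
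\end{itemize}
\end{prop}
\begin{proof}
(a) Choose $m_0,r_0,m_1,r_1,m_2$ successively large. Serre's theorems give $d_0$, $d_1$ and the vanishing of cohomology. As a second syzygy on a regular surface, $\Omega$ is locally free over $\CO_{X_k}$.

After splitting $A$, a morphism $T_2\to\Omega$ becomes a morphism from $(H^{-m_2})^{nr_2}$ to a vector bundle $\Omega_0$ of the same rank. We may assume that $\Omega_0(m_2)$ is globally generated with ample determinant. By Bertini's theorem for degeneracy loci, the determinant of a general such morphism defines a curve which is smooth outside the locus of corank at least $2$. That locus has codimension $4$, so it is empty. Since $k$ is infinite, we can choose $d_2$ over $k$.

(b) On the open subset where $Q_z(m_0)$ has no higher cohomology, the maps $d_0$ form a vector bundle. On the open subset of this bundle where $d_0$ is surjective, its kernel is flat over the base. Repeat this for $d_1$ and $d_2$. Injectivity of $d_2$ is an open condition. So is smoothness of $c(\Omega/T_2)$, by the construction of its equation which follows.

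(c) Over a field, the sequence $0\to T_2\to T_1\to T_0\to0$ is exact at the generic point of $X$. Choose a splitting $\sigma$ of $d_1$ there, and put
$$\rho=\Nrd\big((d_2,\sigma):T_2\oplus T_0\dashrightarrow T_1\big).$$
This is a rational section of a power of $H^n$, and it does not depend on $\sigma$. Counting lengths at the points of codimension one gives
$$\dv(\rho)=c(\Omega/T_2)-c(Q).$$
So $s\rho$ is a regular section whose divisor is $c(\Omega/T_2)$.

In a family, $s\rho$ is a rational section which is regular and invertible at the generic point of every fibre. It is regular on the generic fibre, so its polar divisor is a union of fibres, and is therefore empty. We obtain a morphism $\CP\to U$.

A square matrix whose determinant defines a smooth curve has corank at most $1$ everywhere. Its cokernel is then an invertible sheaf on that curve. Hence $\Omega/T_2$ is locally free of rank $n$ on $\CD\times_U\CP$, and it defines $\lambda$. Its Hilbert polynomial is determined by those of $Q$ and the $T_i$, and this determines $d$. The last two assertions hold by construction.
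\end{proof}

\subsection{Nearby points on a curve}
Fix $\nu\geq1$. For a finite place $v$, choose $0<\epsilon_v<1$ such that the binomial series $(1+y)^{1/\nu}$ converges for $|y|\leq\epsilon_v$. The point of the next lemma is that $\epsilon_v$ does not depend on the curve.

\begin{lem}\label{disc}
Let $B$ be a smooth geometrically connected affine curve over $K_v$, and let $x,y\in B(K_v)$. Assume one of the following:
\begin{itemize}
\item[(i)] $v$ is finite, and some $K_v$-analytic map from the closed unit disc to $B$ sends $0$ to $x$ and a point $c\in K_v$ with $|c|\leq\epsilon_v$ to $y$;
\item[(ii)] $v$ is real, and $x$ and $y$ lie in the same connected component of $B(K_v)$.
\end{itemize}
Then $x-y$ is divisible by $\nu$ in $\Pic(\bar B,\infty)$.
\end{lem}
\begin{proof}
Map $B$ to its generalized Jacobian $J$ by $b\mapsto b-x$, and pull back multiplication by $\nu$. This gives a $J[\nu]$-torsor over $B$ with a rational point above $x$. We must find a rational point above $y$. In case (ii), lift a path.

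In case (i), pull the torsor back to the disc. After a finite extension of $K_v$, it becomes a product of Kummer coverings defined by units $u$ with $u(0)=1$. Such a unit satisfies $|u(t)-1|\leq|t|$. The torsor is therefore geometrically trivial over the disc of radius $|c|$. Its component through the given rational point maps isomorphically onto that disc.
\end{proof}

\section{Proofs of Theorems \ref{mainA} and \ref{mainB}}

\subsection{A moving lemma}
The following argument is of the kind used in \cite{Sal,CT00,Fro}. Only one linear equivalence class is involved, so no hypothesis on the Jacobian is needed.

Let $B$ be a smooth geometrically connected affine curve over $K$, and let $\alpha\in\Br(B)$ be killed by $\nu$. We call a divisor on $B$ or on $B_{K_v}$ \emph{split} if $\alpha$ vanishes at every point of its support.

\begin{lem}\label{moving}
Let $z$ be a divisor on $B$. Assume that, for every $v$, the class of $z$ in $\Pic(\bar B_{K_v},\infty)/\nu$ contains a split divisor. Then the class of $z$ in $\Pic(\bar B,\infty)/\nu$ contains a split divisor.
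\end{lem}
\begin{proof}
Fix a nonzero effective divisor $\Theta$ on $B$. Choose a finite set $\Sigma$ of places, containing the archimedean ones, such that the following hold over the ring $\CO_\Sigma$ of $\Sigma$-integers:
\begin{itemize}
\item $\bar B$ extends to a smooth proper curve $\bar\CB$;
\item the closure of $\infty$ is finite \'etale, and does not meet the closures of $z$ and $\Theta$;
\item $\alpha$ extends to the complement $\CB$ of the closure of $\infty$.
\end{itemize}

Choose $v_0\notin\Sigma$ which splits completely in the residue fields of $\infty$ and in their cyclic extensions defined by the residues of $\alpha$. Over $\CO_{v_0}$, the class $\alpha$ is unramified in codimension one on $\bar\CB$. By purity it lies in $\Br(\bar\CB_{\CO_{v_0}})$, which is zero by Artin's theorem \cite[Thm. 3.1]{Gro}. Thus every divisor on $B_{K_{v_0}}$ is split.

Let $v\in\Sigma$. We claim that, for all large $k$, the class of $z+\nu k\Theta$ in $\Pic(\bar B_{K_v},\infty)$ contains a reduced effective split divisor $E_v$.

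By Krasner's lemma and the local constancy of $\alpha$, the reduced effective split divisors form an open subset of $(\Sym^iB)(K_v)$ for each $i$. For any closed point $y$ of $B_{K_v}$, the divisor $\nu y$ is a limit of such divisors. If $v$ is finite, use points near $y$ whose residue field has degree $\nu$ over $K_v(y)$. If $v$ is archimedean and $\alpha(y)\neq0$, then $y$ is real and $\nu$ is even, and we use complex points near $y$. The remaining case is clear.

Fix a reduced effective split divisor $G$ whose degree $i$ is so large that the Abel--Jacobi map from $\Sym^iB$ to the degree $i$ component of the generalized Picard scheme is smooth. Every class near that of $G$ is then represented by a divisor near $G$.

By assumption, $z\sim z_v+\nu y_v$ with $z_v$ split. After changing $y_v$, we may take $z_v$ effective. For large $k$, Riemann--Roch gives an effective divisor $Y\sim y_v+k\Theta-G$ on $B_{K_v}$. Then
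$$
z+\nu k\Theta\sim\big(z_v+(\nu-1)G+\nu Y\big)+G .
$$
Perturb the divisor in parentheses to a reduced split divisor disjoint from $G$, and correct the change of class by moving $G$. A general sufficiently small perturbation keeps the two parts disjoint. This proves the claim.

Now fix a large $k$, and consider the affine space
$$
\{\phi\in H^0(\bar B,\CO(z+\nu k\Theta)):\ \phi|_\infty=1\}.
$$
It has a model over $\CO_\Sigma$, defined using $\bar\CB$, and this model has integral points because $H^1$ vanishes on every fibre. For $v\in\Sigma$, the divisor $E_v$ gives a $K_v$-point $\phi_v$. By strong approximation, there is a $K$-point $\phi$ which is close to each $\phi_v$ and integral outside $\Sigma\cup\{v_0\}$. Put
$$E=\dv(\phi)+z+\nu k\Theta .$$

This is an effective divisor on $B$. It is split over $K_v$ for $v\in\Sigma$ by openness, and for $v=v_0$ by the choice of $v_0$. For any other $v$, its closure in $\bar\CB_{\CO_v}$ misses the closure of $\infty$. Its points then extend to integral points of $\CB$, where $\alpha$ vanishes. By the Albert--Brauer--Hasse--Noether theorem, $E$ is split.
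\end{proof}

\subsection{Rigidity}
We return to $M$, $\alpha$ and $\Xi$.

\begin{prop}\label{rigidity}
Let $S$ be a finite set of finite or real places, and let $p_v\in M(K_v)$ for $v\in S$. Then there are neighbourhoods $U_v\subset M(K_v)$ of the $p_v$ with the following property.

Let $m_i\in M(K_i)$ be finitely many points over finite extensions of $K$, with signs $\varepsilon_i=\pm1$. For each $v\in S$, suppose that two couples $(i,u)$ with opposite signs $\varepsilon_i$ are marked, where $u$ is a place of $K_i$ above $v$ with $(K_i)_u=K_v$. Suppose that every $i$ occurs in a marked couple, and that
\begin{itemize}
\item[(i)] at each marked couple, $m_i$ lies in $U_v$;
\item[(ii)] $\alpha(m_i)$ vanishes at every unmarked place of $K_i$.
\end{itemize}
Then $\sum_i\varepsilon_i\,\Xi(m_i)=0$.
\end{prop}
\begin{proof}
Replace $M$ by an affine open subset containing the $p_v$, and choose $\nu$ with $\nu\alpha=0$. Put $M'=M\times\Aff^1$, with coordinate $t$ on the second factor, and let $r=\dim M'$.

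For $v\in S$, choose \'etale coordinates on $M_{K_v}$ at $p_v$ which are regular functions vanishing at $p_v$. After scaling, they identify a neighbourhood of $p_v$ with the closed unit polydisc if $v$ is finite, and with the unit cube if $v$ is real. Let $U_v$ be the part where all coordinates have absolute value less than $\epsilon_v$. Here $\epsilon_v$ is as in Lemma \ref{disc} for finite $v$, and $\epsilon_v=1/2$ for real $v$. Let $\Delta_v$ be the product of the polydisc or cube with $\{|t|\leq1\}$.

Given the $m_i$, choose generators $\tau_i$ of $K_i$ over $K$ with distinct minimal polynomials. By weak approximation, we can arrange that $|\tau_i|_u<\epsilon_v$ at the marked places and $|\tau_i|_u>1$ at the other places above $S$. The points $m_i'=(m_i,\tau_i)$ are distinct closed points of $M'$, with residue fields $K_i$. Let $I\subset\CO(M')$ be the ideal of their union.

For $v\in S$, let $x_v,y_v\in\Delta_v$ be the two marked $K_v$-points. Let $l_{1,v},\dots,l_{r-1,v}$ be affine linear functions of the coordinates which define the line through $x_v$ and $y_v$. If $v$ is finite, take them as the first $r-1$ members of an integral affine coordinate system in which $x_v$ is the origin. Then $y_v=(0,\dots,0,c)$ with $|c|\leq\epsilon_v$.

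Let $q_v\in K_v[t]$ be the product of the minimal polynomials of the $\tau_i$ at the unmarked places above $v$. It has no zero on $\Delta_v$, and $q_vl_{j,v}\in I\otimes K_v$.

Choose $F_1,\dots,F_{r-1}$ in a sufficiently large finite-dimensional subspace of $I$, in general position, with $F_j$ close to $q_vl_{j,v}$ for each $v\in S$. By Bertini's theorem with assigned points \cite{AK}, they cut out a smooth geometrically connected affine curve $B$ through the $m_i'$.

If $v$ is finite, the functions $F_j/q_v$ are uniformly close to the $l_{j,v}$ on $\Delta_v$. Together with the last coordinate, they define an automorphism of $\Delta_v$. So $B\cap\Delta_v$ is a closed unit disc in which $x_v$ and $y_v$ have coordinates $0$ and $c$. If $v$ is real, the implicit function theorem gives an arc from $x_v$ to $y_v$ in $B(K_v)$. By Lemma \ref{disc}, $x_v-y_v$ is divisible by $\nu$ in $\Pic(\bar B_{K_v},\infty)$.

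Put $z=\sum\varepsilon_im_i'$. By (ii), $z$ is split over $K_v$ for $v\notin S$. For $v\in S$, it is the sum of $\pm(x_v-y_v)$ and a split divisor. Lemma \ref{moving} therefore gives
$$z=\dv(g)+E+\nu E',$$
with $g=1$ on $\infty$ and $E$ split. The map $\Xi$ kills $E$ and $\nu E'$ by definition, and it kills $\dv(g)$ by Lemma \ref{reciprocity}.
\end{proof}

\subsection{Comparison of symbols}
Both theorems follow from the next proposition. Fix integers $n$ and $e$, an \'etale $K$-algebra $L$ of degree $n$, and the following data:
\begin{itemize}
\item a finite set $S$ of finite or real places, with surjections $i:S\to I$ and $j:S\to J$ onto finite sets;
\item for $i\in I$, a central simple $K$-algebra $A_i$ of degree $n$ which is unramified outside $\{v\in S:i(v)=i\}$, and a pair $(Q_i,s_i)$ of degree $e$ for $A_i$;
\item for $j\in J$, a central simple $K$-algebra $A_j'$ of degree $n$ which is unramified outside $\{v\in S:j(v)=j\}$ and is split by $L$, and a nonzero section $s_j'$ of $H^{ne}$ whose divisor is the norm of an effective divisor $D_j$ on $X_L$.
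\end{itemize}

\begin{prop}\label{comparison}
Assume that the $Q_i$ all have the same Hilbert polynomial. Assume also that, for each $v\in S$, the algebras $A_{i(v)}\otimes K_v$ and $A'_{j(v)}\otimes K_v$ are isomorphic to one algebra $A_v$, and that $s_{i(v)}/s'_{j(v)}$ is a reduced norm from $A_v\otimes K_v(X)$. Then
$$
\sum_{i\in I}[A_i]\cup(\tilde s_i)=\sum_{j\in J}[A_j']\cup(\tilde s_j')\quad\text{in } H^3(K(X)).
$$
\end{prop}
\begin{proof}
Consider any central simple algebra of degree $n$ over an extension $k$ of $K$ which is split by $L\otimes k$. Write $Q_j'$ for the direct image on $X_k$ of $V_{L\otimes k}\otimes_L\CO_{D_j}$. Then $(Q_j',s_j')$ is a pair. Its formation commutes with extension of $k$, and its Hilbert polynomial does not depend on the algebra.

\medskip
\emph{Step 1. The local points.} For each $v\in S$, apply Proposition \ref{degeneration} over $K_v$ to $(Q_{i(v)},s_{i(v)})$ and $(Q'_{j(v)},s'_{j(v)})$. We get $a_v$, $b_v$, $E_v$ and $x_v$, with shapes independent of $v$. Put
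$$
Y_v=Q_{i(v)}\oplus\Coker\,a_v,\qquad Y_v'=Q'_{j(v)}\oplus\Coker\,b_v\oplus x_{v*}V_{E_v},
$$
$$
s_v=s_{i(v)}\Nrd(a_v)=s'_{j(v)}\Nrd(b_v).
$$
Let $W_v$ be the common direct sum of graded pieces of $Y_v$ and $Y'_v$. The modules $Y_v$, $Y_v'$ and $W_v$ have the same Hilbert polynomial, and it does not depend on $v$. Consequently $[E_v:K_v]$ depends only on $j(v)$.

By Proposition \ref{linking}, the pairs $(W_v,s_v)$ have linking complexes of one type, which we now fix. They give points $p_v\in M(K_v)$ on a single variety $M$. Let $U_v$ be the neighbourhoods given by Proposition \ref{rigidity}.

The Rees construction gives a family of pairs over $\Aff^1_{K_v}$ with fibre $(W_v,s_v)$ at $0$ and fibre $(Y_v,s_v)$ at every nonzero point. Its scheme of linking complexes is smooth over $\Aff^1$, and $\lambda$ is continuous. So $(Y_v,s_v)$ has a linking complex whose image lies in $U_v$. The same holds for $(Y_v',s_v)$.

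\medskip
\emph{Step 2. The points indexed by $I$.} Fix $i$. The square maps $a$ of the chosen shape for $A_i$ form an open subset of an affine space over $K$. It carries the family of pairs
$$\big(Q_i\oplus\Coker\,a,\ s_i\Nrd(a)\big).$$
By Proposition \ref{linking}(b), its scheme of linking complexes satisfies weak approximation. By Step 1, we obtain $w_i\in M(K)$ which lies in $U_v$ whenever $i(v)=i$. Propositions \ref{linking}(c) and \ref{known}(a) give
$$
\alpha(w_i)=[A_i],\qquad \Xi(w_i)=[A_i]\cup(\tilde s_i).
$$

\medskip
\emph{Step 3. The points indexed by $J$.} Fix $j$, and let $v$ range over the places with $j(v)=j$. The $E_v$ have the same degree, so by Krasner's lemma there is an \'etale $K$-algebra $E$ with $E\otimes K_v\cong E_v$ for these $v$. The Weil restriction $R$ of $X_E$ to $K$ is smooth and geometrically connected.

Over $K_v$, consider the family of pairs
\begin{equation}\label{family}
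\big(Q_j'\oplus\Coker\,b\oplus x_*V_{E_v},\ s_j'\Nrd(b)\big),
\end{equation}
parametrized by square maps $b$ of the chosen shape and by $x\in R$. Let $R_v\subset R(K_v)$ be the set of $x$ for which some $b$ and some linking complex give a point of $U_v$. This set is open, by Proposition \ref{linking}(b), and it contains $x_v$, by Step 1.

By Moret-Bailly's theorem \cite[Thm. 1.3]{MB}, there are a finite extension $K_j/K$ in which these places $v$ split completely, and a point $x\in R(K_j)$ which lies in $R_v$ at every place above $v$. Choose \emph{one} place $u_v$ of $K_j$ above each $v$.

The invariants of the $A_v$ are those of $A_j'$, so their sum is zero. Hence there is a central simple $K_j$-algebra $A_j''$ of degree $n$ which is isomorphic to $A_v$ at $u_v$ and is split at all other places. Comparing invariants gives $\Cor[A_j'']=[A_j']$. Both $L\otimes K_j$ and $E\otimes K_j$ split $A_j''$, because they do so locally.

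We can therefore form the family \eqref{family} for $A_j''$ over $K_j$, with this $x$ fixed and only $b$ varying. Its scheme of linking complexes satisfies weak approximation over $K_j$. We obtain $m_j\in M(K_j)$ which lies in $U_v$ at each $u_v$, with
$$
\alpha(m_j)=[A_j''],\qquad \Xi(m_j)=\Cor\big([A_j'']\cup(\tilde s_j')\big)=[A_j']\cup(\tilde s_j').
$$

\medskip
\emph{Step 4. Conclusion.} Give the $w_i$ the sign $+1$ and the $m_j$ the sign $-1$. For $v\in S$, mark $w_{i(v)}$ at $v$ and $m_{j(v)}$ at $u_v$. Proposition \ref{rigidity} gives the claim.
\end{proof}

\subsection{Proof of Theorem \ref{mainA} and Corollary \ref{HS}}
\begin{proof}[Proof of Theorem \ref{mainA}]
Let $n$ be the degree of $A$. Let $S$ be its set of ramified places, which we may assume to be nonempty. Choose $e$ and a nonzero section $t$ of $H^e$ such that $s=ft^n$ is a regular section of $H^{ne}$. By (i) and Lemma \ref{cycle}(b), there is a pair $(Q,s)$.

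Let $L$ be a maximal \'etale subalgebra of $A$, and put $s'=h^{ne}$. The divisor of $s'$ is the norm of $e\cdot\dv(h)_L$. By (ii), $s/s'=f\tilde t^{\,n}$ is a reduced norm over $K_v(X)$ for $v\in S$. Apply Proposition \ref{comparison} with one-element sets $I$ and $J$, and with the algebra $A$ on both sides. It gives
$$[A]\cup(f)=[A]\cup(\tilde s)=[A]\cup(1)=0.\qedhere$$
\end{proof}

\begin{proof}[Proof of Corollary \ref{HS}]
Since the index of $A$ is squarefree, the period and the index of $A$ agree over every extension field. The residue of $[A]\cup(f)$ along $D$ is $\pm\ord_D(f)[A_{K(D)}]$. So condition (i) of Theorem \ref{mainA} says exactly that $[A]\cup(f)$ is unramified.

By Proposition \ref{known}(a) and (b), condition (ii) says that this class vanishes over every $K_v(X)$, and the conclusion says that $f$ is a reduced norm. This proves (a). Statement (b) now follows from Proposition \ref{known}(c).
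\end{proof}

\subsection{Proof of Theorem \ref{mainB}}
\begin{proof}
Put $\ell=[L:K]$, and let $\psi$ be a character defining $L$. The class $\xi=\sum\chi_i\cup(b_i)$ is killed by $\ell$. After an extension of degree prime to $\ell$, we may assume that $X$ has a rational point $x_0$.

Let $\Gamma\subset K(X)^*$ be the group of functions whose divisor is a norm from $X_L$. Write $\chi_i=\psi\cup(g_i)$. Since $\chi_i$ is unramified, $\ord_D(g_i)$ is divisible by $\ell$ for every curve $D$ which stays integral over $L$. Thus $g_i\in\Gamma$, and $\xi$ is the image under the cup product of an element
$$\theta\in\Br(L/K)\otimes\Gamma.$$

Let $V$ be the infinite set of places which do not split in $L$. By class field theory, $\Br(L/K)$ is the kernel of the sum map $\bigoplus_{v\in V}\frac1\ell\ZZ/\ZZ\to\QQ/\ZZ$. Hence $\theta$ corresponds to a finitely supported family $(\gamma_v)_{v\in V}$ in $\Gamma/\Gamma^\ell$ with product $1$. The image of $\xi$ in $H^3(K_v(X))$ is the cup product of $\gamma_v$ with the class of invariant $1/\ell$. By Proposition \ref{known}(b), $\gamma_v$ is a reduced norm over $K_v(X)$ from every central simple $K_v$-algebra of degree $\ell$.

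Choose an even number of distinct places $v_1,\dots,v_{2k}\in V$ containing the support of $(\gamma_v)$, and read indices modulo $2k$. Let $f_m\in\Gamma$ represent $\gamma_{v_1}\cdots\gamma_{v_m}$. Let $\beta_m\in\Br(L/K)$ have invariant $1/\ell$ at $v_m$, invariant $-1/\ell$ at $v_{m+1}$, and no other nonzero invariant. Comparing local components gives $\theta=\sum_m\beta_m\otimes f_m$, so
$$
\xi=\sum_{m\ \mathrm{odd}}\beta_m\cup(f_m)-\sum_{m\ \mathrm{even}}(-\beta_m)\cup(f_m).
$$

We apply Proposition \ref{comparison} with $n=\ell$. Let $I$ be the set of odd indices and $J$ the set of even indices. The place $v_m$ is sent to the two indices $m-1$ and $m$. Take $[A_m]=\beta_m$ for $m$ odd, and $[A'_m]=-\beta_m$ for $m$ even. The two algebras attached to $v_m$ have the same invariant there, and $f_m/f_{m-1}$ is a reduced norm over $K_{v_m}(X)$.

Choose a nonzero section $t$ of some $H^e$ such that all $f_mt^\ell$ are regular, and use these as the sections. Their divisors are effective and are norms from $X_L$. As $\ell$ is prime, they are norms of effective divisors. For $m$ odd, Lemma \ref{cycle}(b) supplies a pair $(Q_m,f_mt^\ell)$.

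The Hilbert polynomials of the $Q_m$ have the same linear term. Their constant terms are divisible by $\ell^2$, since the cohomology groups of $Q_m$ are modules over the division algebra $A_m$. Adding copies of the module $A_m$ supported at $x_0$ makes the constant terms equal. All hypotheses of Proposition \ref{comparison} now hold, and $\xi=0$.
\end{proof}

\section{Applications}\label{applications}

\subsection{Proof of Theorem \ref{rational}}
Let $X$ be geometrically rational. Put $\Lambda=\Pic(X_{\bar K})$, and identify $\Lambda$ with its dual by the intersection form. Let $T$ be the torus with $T(\bar K)=\Lambda\otimes\bar K^*$. For a field $k\supset K$, put
$$\mathcal M=K_2(\bar k(X))/K_2(\bar k),\qquad
\mathcal Z=\Ker\Big(\bigoplus_D\bar k(D)^*\to\bigoplus_x\ZZ\Big),$$
where $D$ and $x$ run over the curves and the closed points of $X_{\bar k}$.

Bloch \cite{Blo} constructed an exact sequence $0\to\mathcal M\to\mathcal Z\to T(\bar k)\to0$. It induces an exact sequence
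$$
A_0(X_k)\stackrel{\Phi}{\lra}H^1(k,T)\stackrel{\partial}{\lra}H^2(k,\mathcal M),
$$
and $\Phi$ is compatible with restriction and corestriction. If $X_k$ has a zero-cycle of degree one, then $\Phi$ is injective, and
\begin{equation}\label{k2}
H^1(k,\mathcal M)=0,\qquad H^0(k,\mathcal M)=K_2(k(X))/K_2(k).
\end{equation}
These results are due to Colliot-Th\'el\`ene and Suslin (cf. \cite{CT83} and \cite[\S3]{Kah93}). The second map in \eqref{cts} is obtained from $\Phi$ and local duality.

\begin{proof}[Proof of Theorem \ref{rational}]
Let $(z_v)$ be an $\ell$-primary element in the kernel of the second map of \eqref{cts}. By Tate--Nakayama duality, there is an $\ell$-primary class $c\in H^1(K,T)$ with localizations $\Phi(z_v)$. Since $\Phi$ is injective over each $K_v$, it suffices to show that $c\in\Phi(A_0(X))$.

By restriction and corestriction, we may pass to an extension of degree prime to $\ell$. So we may assume that $X$ has a rational point $x_0$, and that $G=\Gal(L/K)$ has order $1$ or $\ell$. If $G$ is trivial, then $c=0$. Otherwise, choose a generator of $G$ and let $\psi$ be the corresponding character.

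By Hilbert's Theorem 90, $H^1(K,T)=\hat H^{-1}(G,\Lambda\otimes L^*)$. The cup product
$$\hat H^{-1}(G,\Lambda)\otimes K^*\lra \hat H^{-1}(G,\Lambda\otimes L^*)$$
is surjective. Indeed, $\Lambda\otimes\ZZ_{(\ell)}$ is a direct sum of copies of the trivial module, the regular module and its augmentation ideal. For the first two the target is zero, and for the third the claim follows by dimension shifting.

Write $c=\sum[D_i]\otimes b_i$, where the $D_i$ are divisors on $X_L$ which avoid $x_0$ and have principal norm. Let $N(D_i)=\dv(g_i)$, with $g_i\in K(X)^*$ and $g_i(x_0)=1$. Put
$$\omega=\sum\{g_i,b_i\}\in K_2(K(X)),\qquad \chi_i=\psi\cup(g_i)\in\Ker(\Br(X)\to\Br(X_L)).$$

Let $k$ be $K$ or a completion of $K$, and suppose that $k'=k\otimes L$ is a field. By \eqref{k2} over $k$ and $k'$, inflation gives an injection
$$
K_2(k(X))\big/\big(K_2(k)+N K_2(k'(X))\big)\hookrightarrow H^2(k,\mathcal M).
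$$
The class $c$ lifts to the element $\sum D_i\otimes b_i$ of $\mathcal Z$, whose norm is the tame symbol of $\omega$, up to sign. Hence $\partial(c_k)$ is the image of $\pm\omega$.

For $k=K_v$ we have $\partial(c_k)=0$. So $\psi\cup\omega=\sum\chi_i\cup(b_i)$ comes from $H^3(K_v)$. It specializes to zero at $x_0$, so it is zero in $H^3(K_v(X))$. It is also zero when $v$ splits in $L$.

By Theorem \ref{mainB}, $\psi\cup\omega=0$ in $H^3(K(X))$. By Proposition \ref{known}(d), $\omega$ is a norm from $K_2(L(X))$. Thus $\partial(c)=0$, and $c$ lies in the image of $\Phi$.
\end{proof}

\subsection{A finiteness statement}
For a curve, the finiteness of the unramified part of the local--global kernel in degree two is Artin's question. The following is a partial analogue in degree three.

\begin{cor}
Let $A$ have squarefree index. Assume that, at every finite place $v$, the index $n_v$ of $A_{K_v}$ is prime to the residue characteristic. Then the group
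$$H^3_{\nr}(X)\cap\big([A]\cup K(X)^*\big)$$
is finite.
\end{cor}
\begin{proof}
By Corollary \ref{HS}, the group embeds into the product of the groups $H^3_{\nr}(X_{K_v})[n_v]$, taken over the ramified places. By \cite{MS}, each factor equals $H^3_{\nr}(X_{K_v},\mu_{n_v}^{\otimes2})$. Consider the Bloch--Ogus exact sequence
$$H^3(X_{K_v},\mu_{n_v}^{\otimes 2})\lra H^3_{\nr}(X_{K_v},\mu_{n_v}^{\otimes2})\lra\CH_0(X_{K_v})/n_v .$$
Its first term is finite. For finite $v$, the last term is finite by the theorem of Saito and Sato \cite{SS} together with Gabber's alterations (cf. \cite{CT11}). For real $v$, it is finite by \cite{CTI}.
\end{proof}

\subsection{Examples}
\begin{prop}
Let $F$ be a finitely generated field of transcendence degree $2$ over $\QQ$. If $-1$ is a sum of squares in $F$, then it is a sum of four squares.
\end{prop}
\begin{proof}
Write $F=K(X)$, where $K$ is the algebraic closure of $\QQ$ in $F$. Take $A=(-1,-1)_K$ and $f=-1$. Condition (i) of Theorem \ref{mainA} holds because $\dv(f)=0$. At a finite place, every element of $K_v^*$ is a reduced norm. At a real place, $-1$ is a sum of four squares in $K_v(X)$ by Pfister's theorem \cite{Pfi}. Theorem \ref{mainA} and Proposition \ref{known}(b) give the claim.
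\end{proof}

\begin{prop}
Let $X_0$ be a del Pezzo surface of degree $1$ over $K$, all of whose exceptional curves are defined over $K$. Let $X$ be a nontrivial quadratic twist of $X_0$ by its Bertini involution. Then $X$ has Picard rank one, $H^1(K,\Pic(X_{\bar K}))\cong(\ZZ/2)^8$, and \eqref{cts} is exact.
\end{prop}
\begin{proof}
The base point of the anticanonical pencil is a rational point of $X$. The group $G$ has order $2$. It acts on $\Pic(X_{\bar K})=\ZZ\oplus E_8$ trivially on the first summand and by $-1$ on the second. This gives the first two assertions, and the last follows from Theorem \ref{rational}.
\end{proof}

\end{document}
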